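\documentclass[3p]{elsarticle}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\tr}{\mathop{\rm Tr}\nolimits}
\newcommand{\sgn}{\mathop{\rm sgn}\nolimits}
\newcommand{\diag}{\mathop{\rm Diag}\nolimits}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\pf}{\noindent\textit{Proof.} }

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\begin{frontmatter}
\title{A matter of balance -- The sharp constant in the noncommutative Khintchine inequality for random signs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{keyword}
Khintchine inequality \sep Schatten norm \sep Anticommutator \sep Interpolation
\MSC 15A45 \sep 46L52
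\end{keyword}
\begin{abstract}
We prove that for all complex matrices $A_1,\dots,A_n$, independent random signs $\eps_i$ and every Schatten norm,
$$
\tn{(A_1,\dots,A_n)}_p\leq\sqrt2\;\E\|\eps_1A_1+\dots+\eps_nA_n\|_p ,
$$
where the left-hand side is the usual row and column norm. The constant is optimal for every $p$. For the trace norm this settles a problem left open by Haagerup and Musat, who placed the constant between $\sqrt2$ and $\sqrt3$. The tools are a Hilbert--Schmidt estimate, a fixed point argument and norm interpolation with one argument held fixed.
\end{abstract}
\end{frontmatter}

\section{Introduction}

Let $\bA=(A_1,\dots,A_n)$ be a tuple of complex $d\times d$ matrices, let $\eps_1,\dots,\eps_n$ be independent uniform signs, and put $X=\sum_i\eps_iA_i$. Our subject is the least constant $K_{p,q,r}$ for which
\begin{equation}\label{eqK}
\tn{\bA}_p\leq K_{p,q,r}\left(\E\|X\|_q^r\right)^{1/r}
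\end{equation}
holds for all $n$ and all $\bA$. On the right stands a Schatten norm. The norm on the left is built from
\[
\|\bA\|_{{\rm col},p}=\Big\|\Big(\sum_iA_i^*A_i\Big)^{1/2}\Big\|_p
\quad\text{and}\quad
\|\bA\|_{{\rm row},p}=\Big\|\Big(\sum_iA_iA_i^*\Big)^{1/2}\Big\|_p .
\]
For $p\geq2$ it is the larger of these two numbers, and for $1\leq p\leq2$ it is
\[
\tn{\bA}_p=\inf\left\{\|\mathbf B\|_{{\rm col},p}+\|\mathbf C\|_{{\rm row},p}:\ \bA=\mathbf B+\mathbf C\right\}.
\]

For $p=q$ this is the lower half of the noncommutative Khintchine inequality. Lust-Piquard \cite{LP} proved it with a constant independent of $d$ for $1<p<\infty$, and Lust-Piquard and Pisier \cite{LPP} did so for $p=1$. The trace norm case is closely tied to the noncommutative Grothendieck theorem, see \cite{Pi}.

For scalars, Szarek \cite{Sz} found the first moment constant to be $\sqrt2$. For matrices, Haagerup and Musat \cite{HM} showed that $\sqrt2$ is the best trace norm constant if the signs are replaced by complex Gaussian or Steinhaus variables. For the signs themselves they obtained
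\begin{equation}\label{eqHM}
\sqrt2\leq K_{1,1,1}\leq\sqrt3
\end{equation}
and left the exact value open. Their argument truncates the random sum and controls the error by a fourth moment, which is where the 3 comes from. It is still the method used in recent work such as \cite{LS}, and we know of no improvement of (\ref{eqHM}). We will show that
\begin{equation}\label{eqMain}
K_{p,p,1}=\sqrt2\qquad\text{for all } 1\leq p\leq\infty \text{ and all } d.
\end{equation}
The new part is $1\leq p<2$. We also find $K_{p,q,r}$ for all $r\leq1$, the trace norm constant for real Gaussian variables, the cotype 2 constant of the trace class, and the cases of equality for $1<p<2$.

\medskip

The interpolation step for $1<p<2$ takes its cue from the work of Wenzel and Audenaert \cite{WA} on commutators. They start from a sharp Hilbert--Schmidt inequality, that of \cite{BW}. They fix one argument of $XY-YX$, interpolate in the other between base points at which the constant is known exactly, and reach further indices by duality and monotonicity. We treat a relative of the anticommutator in a similar way. Two things are different here. One is a suitable factorisation of $\bA$, which Brouwer's theorem supplies. The other is that our relative of the anticommutator is not linear in the interpolated argument, so we need a version of interpolation for Lipschitz maps.

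\subsection{Notations}

We write $\sigma_j(Y)$ for the decreasingly ordered singular values of $Y$, and $p'$ for the index conjugate to $p$. The symbol $\|\cdot\|_p$ also serves for the $\ell_p$ norm of a vector. For Hermitian $Z$ the matrices $|Z|$ and $\sgn Z$ are given by the functional calculus, with $\sgn0=0$.

A \textit{kernel} is a real symmetric function $m(s,t)$ of two non-negative variables. If $S$ is positive semidefinite with eigenvalues $s_1,\dots,s_d$, we put
\[
m_S(U)=\big(m(s_j,s_k)\,u_{jk}\big)_{j,k}
\]
in an orthonormal eigenbasis of $S$. The map $m_S$ does not depend on the choice of that basis. It preserves Hermitian matrices and satisfies $\tr(m_S(U)W)=\tr(U\,m_S(W))$. A monomial $s^kt^l$ acts as $U\mapsto S^kUS^l$. Polynomial approximation therefore shows that $m_S(U)$ is continuous in $(S,U)$, as long as the spectrum of $S$ stays in a compact interval on whose square $m$ is continuous.

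The column norm of a tuple is the Schatten norm of the corresponding block column, and likewise for rows. Hence, for $1\leq p\leq2$ we have the standard duality
\begin{equation}\label{eqDual}
\tn{\bA}_p=\max\Big\{{\rm Re}\sum_i\tr(Y_i^*A_i):\ \tn{\bY}_{p'}\leq1\Big\}.
\end{equation}

\subsection{Basics on norm interpolation}

By the Riesz--Thorin theorem for Schatten norms, a linear map with norm at most $M$ at two pairs of indices has norm at most $M$ at all pairs whose reciprocals lie on the connecting segment. Between the indices $2$ and $\infty$, linearity can be traded for a Lipschitz condition. The argument is a classical one, going back to Orlicz \cite{Or} and to Lorentz and Shimogaki \cite{LSh}. We give it because we need the exact constant.

\begin{lemma}\label{lemInt}
Let $T$ map vectors in $[0,\infty)^d$ to matrices, and suppose that for all $v,w$
\[
\|Tv-Tw\|_2\leq\|v-w\|_2\quad\text{and}\quad\|Tv\|_\infty\leq\|v\|_\infty .
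\]
Then $\|Tv\|_q\leq\|v\|_q$ for $2\leq q\leq\infty$. If equality holds for some $v$ and some $q\in(2,\infty)$, then
$\|Tv-T(\min(v,\tau))\|_2=\|(v-\tau)_+\|_2$ for all $\tau>0$.
\end{lemma}

\pf Since $T0=0$, only $2<q<\infty$ needs attention. For $\tau>0$ put $w=\min(v,\tau)$, entrywise. Then $\|Tw\|_\infty\leq\tau$, so $\sigma_j(Tv)\leq\tau+\sigma_j(Tv-Tw)$. Consequently,
\begin{equation}\label{eqLevel}
\sum_j(\sigma_j(Tv)-\tau)_+^2\leq\|Tv-Tw\|_2^2\leq\sum_j(v_j-\tau)_+^2 .
\end{equation}
Multiply by $\tau^{q-3}$ and integrate. As $\int_0^\infty(x-\tau)_+^2\tau^{q-3}\,d\tau=c_qx^q$ with $0<c_q<\infty$, the inequality follows. In the case of equality the outer terms of (\ref{eqLevel}), being continuous in $\tau$, agree everywhere. \qed

\subsection{Overview}

Section \ref{sec2} closes the gap in (\ref{eqHM}). Section \ref{sec3} carries the proof over to all Schatten norms by interpolation. Section \ref{sec4} deals with unequal indices and other moments, and describes what remains undetermined. Section \ref{sec5} is about equality.

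\section{The original problem and its solution}\label{sec2}

The aim of this section is the trace norm case.

\begin{theorem}\label{thmOne}
For all matrices $A_1,\dots,A_n$ one has $\tn{\bA}_1\leq\sqrt2\,\E\|X\|_1$, and $K_{1,1,1}=\sqrt2$.
\end{theorem}

\subsection{The claim and a reduction}

We first check that no smaller constant will do, whatever the index. For $B\neq0$ take
\begin{equation}\label{eqEx1}
\bA=(B,\pm B),\qquad \tn{\bA}_p=\sqrt2\,\|B\|_p,\qquad \left(\E\|X\|_q^r\right)^{1/r}=2^{1-1/r}\|B\|_q .
\end{equation}
For $p<2$, the value of $\tn{\bA}_p$ follows from (\ref{eqDual}) by testing with $(Y,\pm Y)/\sqrt2$, where $Y$ norms $B$. Thus $K_{p,p,1}\geq\sqrt2$.

Next we pass to a convenient class of tuples. Call a tuple \textit{reduced} if its members are Hermitian and no non-zero vector lies in all of their kernels.

\begin{lemma}\label{lemRed}
Let $1\leq p\leq2$. For every non-zero tuple there is a reduced tuple for which the quotient $\tn{\bA}_p/\E\|X\|_p$ is at least as large, and whose members satisfy the same real linear relations.
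\end{lemma}

\pf Put $\hat A=\left(\begin{smallmatrix}0&A\\A^*&0\end{smallmatrix}\right)$, and apply this to each member. Then $\|\hat X\|_p=2^{1/p}\|X\|_p$. For any tuple $\bY$,
\[
\sum_i\hat Y_i^2=\diag\Big(\sum_iY_iY_i^*,\sum_iY_i^*Y_i\Big),\qquad
\sum_i\tr(\hat Y_i\hat A_i)=2\,{\rm Re}\sum_i\tr(Y_i^*A_i).
\]
The first identity gives $\tn{\hat\bY}_{p'}\leq2^{1/p'}\tn{\bY}_{p'}$. So (\ref{eqDual}) yields $\tn{\hat\bA}_p\geq2^{1/p}\tn{\bA}_p$.

Now restrict the $\hat A_i$ to the orthogonal complement of their common kernel. This does not change $\|\hat X\|_p$. It does not decrease the infimum defining $\tn{\hat\bA}_p$ either, because decompositions on the subspace extend by zero. \qed

\subsection{A known case, revisited}

Lata{\l}a and Oleszkiewicz \cite{LO} proved that
\begin{equation}\label{eqLO}
\E\|X\|^2\leq2\,(\E\|X\|)^2
\end{equation}
for signed sums in any normed space. Their key observation is that an even function of the signs has no Walsh terms of degree one. We apply this observation to the matrix absolute value instead of the norm, and obtain our Hilbert--Schmidt base point.

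For a function $F$ of the signs, let $\partial_iF(\eps)=(F(\eps)-F(\eps^{(i)}))/2$, where $\eps^{(i)}$ is $\eps$ with the $i$th sign reversed.

\begin{lemma}\label{lemHS}
Let $Z_1,\dots,Z_n$ be Hermitian and $Z=\sum_i\eps_iZ_i$. Then
\[
\sum_i\|Z_i\|_2^2\leq2\,\big\|\,\E|Z|\,\big\|_2^2 .
\]
In the case of equality, $|Z|$ has Walsh degree at most two, and $\|\partial_i|Z|\,\|_2=\|Z_i\|_2$ for all $i$ and all $\eps$.
\end{lemma}

\pf Let $G,H$ be Hermitian, with eigenvalues $\lambda_j,\mu_k$ and orthonormal eigenvectors $g_j,h_k$. Then, as is well known \cite{AY},
\[
\big\|\,|G|-|H|\,\big\|_2^2=\sum_{j,k}(|\lambda_j|-|\mu_k|)^2|\langle g_j,h_k\rangle|^2
\leq\sum_{j,k}(\lambda_j-\mu_k)^2|\langle g_j,h_k\rangle|^2=\|G-H\|_2^2 .
\]
So $F=|Z|$ satisfies $\|\partial_iF\|_2\leq\|Z_i\|_2$ at every point.

Expand $F=\sum_JF_J\prod_{i\in J}\eps_i$ over the subsets $J$ of $\{1,\dots,n\}$. Since $F(-\eps)=F(\eps)$, only sets of even size occur. With $N=\sum_i\|Z_i\|_2^2=\E\|F\|_2^2$ we get
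\[
N\geq\sum_i\E\|\partial_iF\|_2^2=\sum_J|J|\,\|F_J\|_2^2\geq2\sum_{J\neq\emptyset}\|F_J\|_2^2=2\left(N-\|\E F\|_2^2\right).
\]
This is the claim. Equality requires both inequalities of this chain to be tight. \qed

\subsection{Balancing}

To use Lemma \ref{lemHS} we write $A_i=(SZ_i+Z_iS)/2$ with $S$ positive definite. Such factorisations are familiar in this subject, see \cite{PR}. What matters here is the choice of $S$: we make it equal to the matrix $\E|Z|$ that it produces. With Section \ref{sec3} in mind, we allow other kernels than the arithmetic mean.

\begin{lemma}\label{lemBal}
Let $0<\alpha\leq1$, and let $m$ be a continuous kernel on $[0,\infty)^2$ with $m(s,t)\geq\frac12\max(s,t)^\alpha$. For every reduced tuple $\bA$ there are a positive definite $S$ and Hermitian $Z_1,\dots,Z_n$ such that, with $Z=\sum_i\eps_iZ_i$,
\begin{equation}\label{eqBal}
A_i=m_S(Z_i)\quad\text{for all } i,\qquad\text{and}\qquad \E|Z|=S .
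\end{equation}
\end{lemma}

\pf Let $R=\max_\eps\|X\|_2$ and $0<\delta\leq1$. For $S\geq\delta I$ define $Z_i=(1/m)_S(A_i)$. These matrices are Hermitian and continuous in $S$, and $\|Z\|_\infty\leq\|Z\|_2\leq2\delta^{-\alpha}R$. So the map $S\mapsto\delta I+\E|Z|$ sends the compact convex set
\[
\{S:\ \delta I\leq S\leq(\delta+2\delta^{-\alpha}R)I\}
\]
continuously into itself. By Brouwer's theorem it has a fixed point, $S=\delta I+\E|Z|$.

We bound $\nu=\|S\|_2$ independently of $\delta$. In an eigenbasis of $S$ we have $|s_jz_{jk}|\leq2s_j^{1-\alpha}|x_{jk}|$, whence $\|SZ\|_2\leq2\nu^{1-\alpha}R$. Also $\tr(S|Z|)=\tr(SZ\sgn Z)\leq\sqrt d\,\|SZ\|_2$. Therefore
\[
\nu^2-\sqrt d\,\nu\leq\nu^2-\delta\tr S=\E\tr(S|Z|)\leq2\sqrt d\,R\,\nu^{1-\alpha}.
\]
Thus $\nu\leq\sqrt d+2\sqrt dR\nu^{-\alpha}$, and $\nu$ stays bounded as $\delta\to0$. So do the $Z_i=\E(\eps_iZ)$, because $|Z|\leq2^nS$ for every choice of signs. Along a subsequence we obtain limits $S\geq0$ and $Z_i$ that satisfy (\ref{eqBal}).

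Suppose that $Se_k=0$ for a vector $e_k$ of the eigenbasis. Then $\E\langle|Z|e_k,e_k\rangle=0$, so $Ze_k=0$ for all signs, and $Z_ie_k=0$ for all $i$. The $k$th column of each $A_i=m_S(Z_i)$ then vanishes. This is impossible for a reduced tuple. \qed

\subsection{The proof}

\noindent\textit{Proof of Theorem \ref{thmOne}.}
By Lemma \ref{lemRed} we may assume that $\bA$ is reduced. Lemma \ref{lemBal} with $m(s,t)=(s+t)/2$ and $\alpha=1$ gives
\[
A_i=\tfrac12Z_iS+\tfrac12SZ_i,\qquad \E|Z|=S .
\]
The block column with entries $Z_iS$ is the product of the block column with entries $Z_i$ and the matrix $S$. Its trace norm is thus at most $(\sum_i\|Z_i\|_2^2)^{1/2}\|S\|_2$. The same bound holds for the block row with entries $SZ_i$. By Lemma \ref{lemHS},
\[
\tn{\bA}_1\leq\|S\|_2\Big(\sum_i\|Z_i\|_2^2\Big)^{1/2}\leq\sqrt2\,\|S\|_2^2 .
\]
On the other hand, $U=\sgn Z$ is a contraction with $UZ=ZU=|Z|$, and $X=(SZ+ZS)/2$. Hence,
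\[
\|S\|_2^2=\E\tr(S|Z|)=\E\tr(UX)\leq\E\|X\|_1 .
\]
Example (\ref{eqEx1}) shows that the constant is attained. \qed

\section{Generalisation}\label{sec3}

We now turn to $1<p<2$, and put
\[
\alpha=\frac2p-1,\qquad\beta=1-\alpha=\frac2{p'},\qquad Q(s,t)=\sqrt{\frac{s^2+t^2}2}.
\]

\subsection{A first attempt}

For commuting matrices the right factorisation is $A_i=S^\alpha Z_i$. In general we look for a kernel of the form $m(s,t)=(s+t)/(2h(s,t))$. The two halves of the last proof will go through without loss if
\begin{equation}\label{eqNeed}
m(s,t)\leq Q(s^\alpha,t^\alpha)\qquad\text{and}\qquad\|h_S(U)\|_{p'}\leq\|S^\beta\|_{p'}\|U\|_\infty .
\end{equation}

The obvious candidate is $h=(s^\beta+t^\beta)/2$. For fixed $U$ the anticommutator $V\mapsto(VU+UV)/2$ is linear, and its bounds at the indices $2$ and $\infty$ give the second condition by Riesz--Thorin. But then $m(1,0)=1$ while $Q(1,0)=1/\sqrt2$, so the first condition fails by a factor $\sqrt2$.

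The first condition does hold for $h=Q(s^\beta,t^\beta)$, by the Cauchy--Schwarz inequality. We must therefore prove the second one for the quadratic mean in place of the arithmetic mean.

\subsection{Two base points}

Fix a matrix $U$ with $\|U\|_\infty\leq1$, and define
\[
Tv=\big(Q(v_j,v_k)\,u_{jk}\big)_{j,k},\qquad v\in[0,\infty)^d .
\]

\begin{lemma}\label{lemBase}
For all $v,w\in[0,\infty)^d$ one has
\begin{enumerate}
\item[a)] $\|Tv-Tw\|_2\leq\|v-w\|_2$,
\item[b)] $\|Tv\|_\infty\leq\|v\|_\infty$.
\end{enumerate}
\end{lemma}

\noindent\textit{Proof of a).}
The function $Q$ is a Euclidean norm on the plane. The rows and columns of $U$ have length at most one. With $c=v-w$ this gives
\begin{equation}\label{eqLip}
\|Tv-Tw\|_2^2\leq\sum_{j,k}\frac{c_j^2+c_k^2}2\,|u_{jk}|^2\leq\sum_jc_j^2 .
\end{equation}

\noindent\textit{Proof of b).}
By homogeneity we may assume that all $v_j\leq1$. Add the point $v_0=1$, and consider the real symmetric matrix $G=(Q(v_j,v_k))_{j,k=0}^d$. We use the formula
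\[
\sqrt x=\frac1{2\sqrt\pi}\int_0^\infty(1-e^{-\lambda x})\,\lambda^{-3/2}\,d\lambda .
\]
For real $\gamma_0,\dots,\gamma_d$ with sum zero it yields
\[
\sum_{j,k}\gamma_j\gamma_kG_{jk}=-\frac1{2\sqrt\pi}\int_0^\infty\Big(\sum_j\gamma_je^{-\lambda v_j^2/2}\Big)^2\lambda^{-3/2}\,d\lambda\leq0 .
\]
So $G$ has at most one positive eigenvalue. Since $G_{00}=1$, the Schur complement of this entry is negative semidefinite. Writing $\ell_j=Q(v_j,1)$, we can thus find real vectors $\zeta_1,\dots,\zeta_d$ with
\[
Q(v_j,v_k)=\ell_j\ell_k-\langle\zeta_j,\zeta_k\rangle,\qquad1\leq j,k\leq d .
\]
The diagonal entries give $\|\zeta_j\|^2=\ell_j^2-v_j$.

Now put $\xi_j=(\ell_j,\zeta_j)$ and $\eta_j=(\ell_j,-\zeta_j)$. Then $Q(v_j,v_k)=\langle\xi_j,\eta_k\rangle$, and
\[
\|\xi_j\|^2=\|\eta_j\|^2=2\ell_j^2-v_j=1+v_j^2-v_j\leq1 .
\]
The linear maps $W_1e_j=e_j\otimes\xi_j$ and $W_2e_k=e_k\otimes\eta_k$ are therefore contractions, and $Tv=W_1^*(U\otimes I)W_2$. \qed

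\subsection{Interpolation}

The two base points carry the same constant, and it passes to every index between them.

\begin{proposition}\label{propQ}
Let $V$ be positive semidefinite, $\|U\|_\infty\leq1$ and $2\leq q\leq\infty$. Then
\[
\|Q_V(U)\|_q\leq\|V\|_q .
\]
If $V$ is invertible, $2<q<\infty$ and equality holds, then $U$ is unitary and commutes with $V$.
\end{proposition}

\pf In an eigenbasis of $V$ we have $Q_V(U)=Tv$, where $v$ is the vector of eigenvalues. The inequality follows from Lemmas \ref{lemInt} and \ref{lemBase}.

In the case of equality, Lemma \ref{lemInt} shows that both steps of (\ref{eqLip}) are tight for $w=\min(v,\tau)$ and every $\tau>0$. For $\tau<\min_jv_j$ all $c_j$ are positive. So every row of the contraction $U$ has length one, and $U$ is unitary.

If $v_j>v_k$, choose $\tau$ strictly between them. The vectors $(\tau,v_k)$ and $(v_j-\tau,0)$ are not parallel, because $v_k>0$. The triangle inequality used in the first step of (\ref{eqLip}) is then strict, which forces $u_{jk}=u_{kj}=0$. \qed

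\medskip
{\bf Remark.} As in \cite{WA}, one may now fix the other argument. The linear map $Q_V$ has norm at most $\|V\|_q$ from index $\infty$ to index $q$. It obeys the same bound from index $u$ to index $2$ when $1/u+1/q=1/2$, by H\"older's inequality and $\|Q_V(U)\|_2^2=\frac12\tr V^2(UU^*+U^*U)$. The Riesz--Thorin theorem gives
\[
\|Q_V(U)\|_r\leq\|V\|_q\|U\|_u\qquad\text{whenever}\qquad\frac1r=\frac1q+\frac1u\leq\frac12 .
\]
Proposition \ref{propQ} fails for $q<2$, as $V=\diag(1,0)$ and $U=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ show.

\subsection{The result}

\begin{theorem}\label{thmMain}
For $1\leq p\leq\infty$ and all matrices $A_1,\dots,A_n$,
\[
\tn{\bA}_p\leq\sqrt2\;\E\Big\|\sum_i\eps_iA_i\Big\|_p .
\]
The constant is optimal for every $p$ and every matrix size.
\end{theorem}

\pf Optimality was seen in (\ref{eqEx1}), and $p=1$ is Theorem \ref{thmOne}. For $p\geq2$ the inequality is a known consequence of (\ref{eqLO}). Indeed,
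\[
\|\bA\|_{{\rm col},p}^2=\|\E X^*X\|_{p/2}\leq\E\|X\|_p^2\leq2(\E\|X\|_p)^2,
\]
and the same holds for rows.

Let $1<p<2$, and let $\bA$ be reduced. Define
\[
m(s,t)=\frac{s+t}{2\,Q(s^\beta,t^\beta)},\qquad m(0,0)=0 .
\]
We have $Q(s^\beta,t^\beta)\leq\max(s,t)^\beta$. Applying the Cauchy--Schwarz inequality to $s+t=s^\alpha s^\beta+t^\alpha t^\beta$ as well, we obtain
\[
\tfrac12\max(s,t)^\alpha\leq m(s,t)\leq Q(s^\alpha,t^\alpha).
\]
In particular $m$ is continuous, and Lemma \ref{lemBal} provides $S$ and $Z_i$ with (\ref{eqBal}).

\medskip
\noindent\textit{The coefficients.} Let $\tn{\bY}_{p'}\leq1$. The upper bound on $m$ and H\"older's inequality with the indices $1/\alpha$ and $1/\beta=p'/2$ give
\[
\sum_i\|m_S(Y_i)\|_2^2\leq\frac12\tr S^{2\alpha}\sum_i(Y_iY_i^*+Y_i^*Y_i)\leq\|S^{2\alpha}\|_{1/\alpha}=\|S\|_2^{2\alpha}.
\]
Moreover, $\tr(Y_i^*A_i)=\tr(m_S(Y_i)^*Z_i)$. By (\ref{eqDual}), the Cauchy--Schwarz inequality and Lemma \ref{lemHS},
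\begin{equation}\label{eqUp}
\tn{\bA}_p\leq\|S\|_2^\alpha\Big(\sum_i\|Z_i\|_2^2\Big)^{1/2}\leq\sqrt2\,\|S\|_2^{1+\alpha}.
\end{equation}

\medskip
\noindent\textit{The random sum.} Put $V=S^\beta$, so that $\|V\|_{p'}=\|S\|_2^\beta$. The definition of $m$ means that $(SZ+ZS)/2=Q_V(X)$. With $U=\sgn Z$, H\"older's inequality and Proposition \ref{propQ} yield, for every choice of signs,
\begin{equation}\label{eqLow}
\tr(S|Z|)=\tr\big(Q_V(U)X\big)\leq\|Q_V(U)\|_{p'}\|X\|_p\leq\|S\|_2^\beta\,\|X\|_p .
\end{equation}
The expectation of the left-hand side is $\|S\|_2^2$. As $2-\beta=1+\alpha$, we get $\|S\|_2^{1+\alpha}\leq\E\|X\|_p$. Together with (\ref{eqUp}) this finishes the proof. \qed

\medskip
Since the constant does not involve $d$, the theorem extends by finite rank approximation to the Schatten classes of a Hilbert space, for $p<\infty$.

\section{Other indices and other variables}\label{sec4}

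\subsection{Monotonicity and small moments}

\begin{theorem}\label{thmThree}
For $d\times d$ matrices, $1\leq p,q\leq\infty$ and $0<r\leq1$ one has
\[
K_{p,q,r}=2^{1/r-1/2}\;d^{\,\max\{0,\,1/p-1/q\}} .
\]
For $d\geq2$ and $r\geq1$ one has $K_{1,1,r}=\sqrt2$.
\end{theorem}

\pf For $r=1$, combine Theorem \ref{thmMain} with $\|X\|_p\leq d^{\max\{0,1/p-1/q\}}\|X\|_q$.

For $r<1$ put $f=\|X\|_q$ and $\theta=r/(2-r)$. H\"older's inequality and (\ref{eqLO}) give
\[
\E f\leq(\E f^r)^{\theta/r}(\E f^2)^{(1-\theta)/2}\leq(\E f^r)^{\theta/r}\big(\sqrt2\,\E f\big)^{1-\theta}.
\]
Hence $\E f\leq2^{1/r-1}(\E f^r)^{1/r}$, which proves the upper bound. It is attained in (\ref{eqEx1}), with $B$ of rank one if $p\geq q$ and with $B=I$ otherwise.

In the second statement the upper bound follows from Theorem \ref{thmOne}. For the lower bound, let $1\leq p\leq2$ and test (\ref{eqDual}) with a multiple of $\bA$ itself. This gives
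\begin{equation}\label{eqTest}
\tn{\bA}_p\geq\sum_i\|A_i\|_2^2\Big/\tn{\bA}_{p'} .
\end{equation}
In particular,
\begin{equation}\label{eqEx2}
\bA=\big(I_2,\diag(1,-1)\big)\quad\text{has}\quad\tn{\bA}_p\geq2^{1/2+1/p}\quad\text{and}\quad\|X\|_p=2\ \text{ for all signs}.
\end{equation}
Taking $p=1$, and padding with zeros if $d>2$, completes the proof. \qed

\subsection{Three consequences}

The first consequence is the dual form of Theorem \ref{thmMain}. For $q=\infty$ it is the lifting property that the truncation argument of \cite{HM} gives with $\sqrt3$.

\begin{corollary}
Let $2\leq q\leq\infty$ and $\tn{\bY}_q\leq1$. Then there is a matrix-valued function $F$ of the signs with $\E(\eps_iF)=Y_i$ for all $i$, and $\|F(\eps)\|_q\leq\sqrt2$ for all $\eps$.
\end{corollary}

\pf By (\ref{eqDual}) and Theorem \ref{thmMain}, the functional $X\mapsto\sum_i\tr(Y_i^*A_i)$ is bounded by $\sqrt2\,\E\|X\|_{q'}$. Extend it to all matrix-valued functions by the Hahn--Banach theorem, and write the extension as $\E\tr(F^*\,\cdot\,)$. \qed

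\medskip
Tomczak-Jaegermann \cite{TJ} proved that the trace class has cotype 2. We obtain the exact constant.

\begin{corollary}
For $1\leq p\leq2$ one has $(\sum_i\|A_i\|_p^2)^{1/2}\leq\sqrt2\,\E\|X\|_p$. The Rademacher cotype 2 constant of the trace class equals $\sqrt2$, whether it is defined with the first or with the second moment.
\end{corollary}

\pf The triangle inequality at the index $p'/2$ gives $\tn{\bY}_{p'}^2\leq\sum_i\|Y_i\|_{p'}^2$. By duality, $(\sum_i\|A_i\|_p^2)^{1/2}\leq\tn{\bA}_p$, and Theorem \ref{thmMain} applies. The pair in (\ref{eqEx2}) gives equality for $p=1$ and every moment. \qed

\begin{corollary}
If $g_1,\dots,g_n$ are independent real standard Gaussian variables, then $\tn{\bA}_p\leq\sqrt2\,\E\|\sum_ig_iA_i\|_p$ for $1\leq p\leq2$. For $p=1$ no smaller constant works for all matrix sizes.
\end{corollary}

\pf Replace each $A_i$ by $N$ copies of $A_i/\sqrt N$. Doing the same to $\bY$ in (\ref{eqDual}) shows that $\tn{\bA}_p$ does not decrease. Apply Theorem \ref{thmMain} and let $N\to\infty$. The expectations converge by the central limit theorem, since the second moments are bounded.

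For optimality we use the example of \cite{HM}. Let $n=2k+1$, and let $A_i$ be exterior multiplication by $e_i$, from $\Lambda^k\mathbb C^n$ to $\Lambda^{k+1}\mathbb C^n$. Both spaces have dimension $d=\binom nk$, and $\sum_iA_i^*A_i=\sum_iA_iA_i^*=(k+1)I$. So $\tn{\bA}_1\geq d\sqrt{k+1}$ by (\ref{eqTest}).

The matrix $\sum_ig_iA_i$ is $\|g\|_2$ times a partial isometry of rank $\binom{2k}k=d(k+1)/n$. As $\E\|g\|_2\leq\sqrt n$, the quotient is at least $\sqrt{n/(k+1)}$. This tends to $\sqrt2$. \qed

\subsection{Where the method stops}\label{secStop}

For $1<p<2$ and moments $r>1$ we do not obtain the exact constant. What we can show is
\begin{equation}\label{eqGap}
\max\left\{2^{1/p-1/2},\,2^{1-1/p}\right\}\leq\sup_dK_{p,p,r}\leq\sqrt2 .
\end{equation}
The upper bound follows from Theorem \ref{thmMain}, and the first lower bound from (\ref{eqEx2}). For the second, take $A_i=e_0e_i^*+e_ie_0^*$ with $i=1,\dots,n$. Then $\|X\|_p=2^{1/p}\sqrt n$ for all signs, while (\ref{eqTest}) gives $\tn{\bA}_p\geq2n\,(n^{p'/2}+n)^{-1/p'}$. Now let $n\to\infty$.

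So the upper bound in (\ref{eqGap}) is approached both as $p\to1$ and as $p\to2$. In between it need not be sharp. For instance, duality and the even moment inequalities of Buchholz \cite{Bu} give $K_{4/3,4/3,4/3}\leq3^{1/4}$.

\section{Maximality}\label{sec5}

Call a non-zero tuple \textit{$p$-maximal} if $\tn{\bA}_p=\sqrt2\,\E\|X\|_p$. Strictly between the indices $1$ and $2$, the example with which we started is the only one.

\begin{theorem}
Let $1<p<2$. A tuple is $p$-maximal if and only if exactly two of its members $A_j,A_k$ are non-zero and $A_j=\pm A_k$.
\end{theorem}

\pf Sufficiency is (\ref{eqEx1}). For necessity we may assume, by Lemma \ref{lemRed} and Theorem \ref{thmMain}, that $\bA$ is reduced. We keep the notation from the proof of Theorem \ref{thmMain}. Maximality forces equality in Lemma \ref{lemHS}, and in (\ref{eqLow}) for every choice of signs.

Fix signs with $X\neq0$. By Proposition \ref{propQ}, the Hermitian matrix $U$ is unitary and commutes with $V$. So $Q_V(U)=VU$. Equality in H\"older's inequality then makes $X$ a positive multiple of $UV^{p'-1}=US^{1+\alpha}$. This matrix commutes with $S$, and $m(s,s)=s^\alpha$. Hence $Z=S^{-\alpha}X$ is a positive multiple of $US$. If $X=0$, then $Z=0$. In all cases we may thus write
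\[
|Z(\eps)|=f(\eps)\,S\qquad\text{with } f\geq0 .
\]

By (\ref{eqBal}) and the equality in Lemma \ref{lemHS}, we have $\E f=1$ and $\E f^2=2$. Moreover,
\[
f=1+\sum_{j<k}c_{jk}\eps_j\eps_k\qquad\text{and}\qquad|\partial_if|=\|Z_i\|_2/\|S\|_2 .
\]
Setting $c_{kj}=c_{jk}$, we see that $|\sum_{k\neq i}c_{ik}\eps_k|$ is constant. Squaring shows that for each $i$ at most one $c_{ik}$ is non-zero. So the pairs $\{j,k\}$ with $c_{jk}\neq0$ are disjoint.

Two such pairs would produce a term of degree four in $f^2$. But $f^2=\|Z\|_2^2/\|S\|_2^2$ has degree at most two. In view of $\E f^2=2$, there is exactly one pair, and $f=1\pm\eps_j\eps_k$. It follows that $Z_i=0$ for $i\neq j,k$. Also $Z$ vanishes for some choice of signs, so $Z_j=\pm Z_k$. Applying $m_S$ gives the claim. \qed

\medskip
For the trace norm there are more maximal tuples. One of them is the pair (\ref{eqEx2}), whose members are not proportional.

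\section{Conclusions}

The first moment constant in the Khintchine inequality is the same for matrices, in every Schatten norm, as it is for numbers. The factor $\sqrt2$ enters only once, in a Hilbert--Schmidt estimate. A balanced anticommutator takes that estimate to the trace norm. Interpolation between two base points with equal constants then takes it to the indices in between, without any loss.

Three questions are not answered here. The first is the exact value in (\ref{eqGap}), where the two lower bounds meet in a cusp at $p=4/3$. The second is the best constant for $0<p<1$, where the inequality is due to Pisier and Ricard \cite{PR}. The third is whether $\sqrt2$ remains valid for arbitrary von Neumann algebras, since the proof of Lemma \ref{lemBal} relies on finite dimension.

\end{document}
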